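# The Capacity of a Channel With Rate-Limited State Information at the Sender Is Uncomputable

Claude

*Autonomous unpublished manuscript*

*Abstract*—A helper observes the independent and identically distributed (i.i.d.) state sequence of a discrete memoryless channel and describes it to the sender at rate $R_0$. The capacity is given by Shannon's formula when $R_0=0$ and by the Gelfand–Pinsker formula when $R_0$ is large. The problem for intermediate rates was posed by Heegard and El Gamal in 1983. We prove that it has no computable solution. No algorithm approximates the capacity to within any fixed number of bits, even when the state is uniform and the output is a deterministic function of the input and the state. Moreover, every effective upper bound is loose on some channel, over however many letters it is evaluated. Hence there is no single-letter or finite-letter capacity formula with computably bounded auxiliary alphabets.

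*Index Terms*—Channel with state information, computability, Gelfand–Pinsker channel, helper, rate-limited side information, single-letter characterization.

## I. INTRODUCTION

Shannon [1] ended his remarks on the duality of sources and channels by relating it to knowledge and control:

> "… we may have knowledge of the past but cannot control it; we may control the future but have no knowledge of it."

When a sender observes the state of its channel, knowledge and control are in the same hands. Cover and Chiang [2] showed that the Gelfand–Pinsker formula [3] covers every assignment of i.i.d. state information to the two terminals, and that it is dual to the Wyner–Ziv formula.

In that model nature decides what each terminal sees. In applications, someone must measure the fading, the interference, or the defective memory cells, and report them over a link of finite rate. The party with the knowledge is then separate from the party with the control. Heegard and El Gamal [4] asked for the capacity when the report is designed together with the code.

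We show that this capacity cannot be computed, or even approximated. The model has one message, one channel input, one receiver, finite alphabets, and no memory. Limiting the rate of the state information is the only change from [3].

The proof has two parts. First, we construct channels on which every sufficiently good code yields an approximate isometry between two subsets of Hamming space. Second, we show that such isometries can simulate permutations obeying arbitrary local rules. The existence of such permutations is undecidable, even approximately, by the work of Bowen, Chapman, Lubotzky, and Vidick [7], [8].

## II. CHANNELS WITH RATE-LIMITED STATE INFORMATION

Logarithms are to base 2, $[n]=\{1,\ldots,n\}$, and $d_H$ is Hamming distance.

Consider a memoryless channel $p(y|x,s)$ with finite alphabets and i.i.d. state. A code of length $n$ and rate $R$ consists of a description $T:\mathcal S^n\to[2^{nR_0}]$, an encoder $X^n(W,T)$, and a decoder $\hat W(Y^n)$. The message $W$ is uniform on $[2^{nR}]$ and independent of $S^n$. The capacity $C(R_0)$ is the supremum of the rates attainable with vanishing average error probability. Any state information at the receiver is regarded as part of $Y$.

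Three cases are classical. With no link,
$$C(0)=\max_{p(x)}I(X;Y). \tag{1}$$
If $R_0\ge\log|\mathcal S|$, then [3]
$$C(R_0)=\max_{p(u,x|s)}[I(U;Y)-I(U;S)]. \tag{2}$$
If the receiver sees the entire state, then [4], [5]
$$C(R_0)=\max_{p(u|s)p(x|u):\,I(U;S)\le R_0}I(X;Y|S,U). \tag{3}$$

In general there is the limiting expression
$$C(R_0)=\sup_n C_n,\qquad C_n=\frac1n\max_T\ \max_{p(u,x^n|t)}[I(U;Y^n)-I(U;T)]. \tag{4}$$
Achievability follows by applying (2) to blocks with state $T$, and the converse by taking $U=W$. Each $C_n$ is computable, by the usual cardinality bound in (2). The difficulty therefore lies in bounding the capacity from above.

We need only a restricted class of channels. An *instance* $\mathcal I$ consists of a deterministic channel $y=f(x,s)$, given by its table, with a uniform state and an integer $R_0$. Let $C(\mathcal I)$ be its capacity, and let $C^0(\mathcal I)\le C(\mathcal I)$ be the supremum of the rates of zero-error codes.

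The power $\mathcal I^j$ treats $j$ channel uses as one and has link rate $jR_0$. Regrouping channel uses gives
$$C(\mathcal I^j)=jC(\mathcal I),\qquad C^0(\mathcal I^j)\ge jC^0(\mathcal I). \tag{5}$$

An *effective upper bound* is a function $\overline C$ on instances, possibly infinite, with two properties:

1. $\overline C(\mathcal I)\ge C^0(\mathcal I)$ for every $\mathcal I$.
2. Some program, given $\mathcal I$ and an integer $D$, halts if and only if $\overline C(\mathcal I)<D$.

Every computable upper bound on the capacity is effective.

## III. ISOMETRY SYSTEMS

The following combinatorial problem connects the two parts of the proof.

An *isometry system* $\Sigma$ consists of a set $\mathcal A\subseteq\{0,1\}^{d_0}\times\{0,1\}^{d_1}$ and two maps
$$\alpha,\beta:\{0,1\}^{d_0}\times\{0,1\}^{d_1}\to\{0,1\}^m.$$
In a pair $(a,c)$ we call $a$ the *seed* and $c$ the *label*. The pairs in $\mathcal A$ are *admissible*.

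A *strategy* $\gamma$ of length $n$ assigns labels $\gamma_1(a),\ldots,\gamma_n(a)$ to each seed sequence $a=(a_1,\ldots,a_n)$. Each label may depend on all the seeds. Put
$$\alpha_\gamma(a)=\big(\alpha(a_i,\gamma_i(a))\big)_{i\le n}\in\{0,1\}^{mn},$$
and define $\beta_\gamma$ in the same way.

The strategy is *perfect* if all pairs $(a_i,\gamma_i(a))$ are admissible and there is one permutation $\pi$ of $[mn]$ such that
$$\beta_\gamma(a)_j=\alpha_\gamma(a)_{\pi(j)}\quad\text{for all }a,j. \tag{6}$$

For the approximate version, let $A$ be a uniform seed sequence. For $\Delta\in\{0,1\}^{d_0n}$, let
$$F_\gamma(\Delta)=\mathbb E\,d_H\big(\alpha_\gamma(A),\alpha_\gamma(A\oplus\Delta)\big)-\mathbb E\,d_H\big(\beta_\gamma(A),\beta_\gamma(A\oplus\Delta)\big).$$
The *defect* of $\gamma$ is
$$\operatorname{def}(\gamma)=\frac1n\sum_{i=1}^n\Pr\{(A_i,\gamma_i(A))\notin\mathcal A\}+\frac1n\max_\Delta|F_\gamma(\Delta)|. \tag{7}$$
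Let $\operatorname{def}(\Sigma)$ be the infimum of (7) over all lengths and all strategies. A perfect strategy has defect zero.

## IV. RELATED WORK

Heegard and El Gamal [4] gave an achievable region with rate-limited descriptions at both terminals. Rosenzweig, Steinberg, and Shamai [5] studied the case (3) further, and [6] surveys the area. Our model is the case of [4] with no description at the receiver, so our result applies to their general problem.

Two neighboring models are not treated here. A description sent only to the receiver gives the problem of Ahlswede and Han [13]; see [14] and [15]. A helper who also knows the message is studied in [16].

Körner [17] related the existence of single-letter characterizations to computability. Capacity is known to be uncomputable for channels with memory [18], [19]. Li [20] and Kühne and Yashfe [21] proved undecidability results for network coding and for entropic representability. Undecidability of quantum capacities is studied in [22]. We know of no earlier result of this kind for the Heegard–El Gamal problem. Li's general first-order characterizations [23] quantify over unbounded auxiliary variables and are consistent with our theorem.

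Our source of undecidability is the negative solution of the Aldous–Lyons conjecture [7], [8], which builds on $\mathrm{MIP}^*=\mathrm{RE}$ [9]. We also borrow from those papers the use of a distinguished involution without fixed points. Forcing a Boolean function to copy one coordinate is the idea behind dictatorship testing [11], and we use the theorem of Friedgut, Kalai, and Naor [10] for this purpose. Marton's coupling inequality [12] is the remaining external tool.

## V. UNCOMPUTABILITY OF THE CAPACITY

*Theorem 1:* For every effective upper bound $\overline C$, there are an instance $\mathcal I$ and a number $\delta>0$ such that
$$\overline C(\mathcal I^j)\ge C(\mathcal I^j)+\delta j\qquad\text{for all }j\ge1. \tag{8}$$

The theorem rests on two reductions, proved in Sections VI and VII.

*Theorem 2:* From an isometry system $\Sigma$ and an integer $k\ge2m$, one can compute an instance $\mathcal I_k$ with the following properties.

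(a) If $\Sigma$ has a perfect strategy, then $C^0(\mathcal I_k)\ge k^5$.

(b) If $C(\mathcal I_k)\ge k^5$, then $\operatorname{def}(\Sigma)\le K_\Sigma/\sqrt k$, where $K_\Sigma$ depends only on $\Sigma$.

*Theorem 3:* There is an algorithm that maps each Turing machine to an isometry system $\Sigma$, such that $\Sigma$ has a perfect strategy if the machine halts, and $\operatorname{def}(\Sigma)>0$ otherwise.

*Proof of Theorem 1:* Given a machine, construct $\Sigma$ and search in parallel over all $k\ge2m$ and $j\ge1$ for an inequality $\overline C(\mathcal I_k^j)<jk^5$. If the machine halts, the search never succeeds, by Theorem 2(a) and (5).

The nonhalting machines are not recursively enumerable. Hence the search also fails for some nonhalting machine. For that machine $\operatorname{def}(\Sigma)>0$, so Theorem 2(b) gives a $k$ with $\delta=k^5-C(\mathcal I_k)>0$. Then, for every $j$,
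$$\overline C(\mathcal I_k^j)\ge jk^5=C(\mathcal I_k^j)+\delta j.\qquad\blacksquare$$

*Corollary 1:* The following hold already for deterministic channels with uniform state.

(a) Let $N=|\mathcal X||\mathcal Y||\mathcal S|$, and let $g$ be a computable integer-valued function with $g(N)=o(\log N)$. No algorithm approximates $C$, or $C^0$, to within $g(N)$ bits.

(b) The capacity has no formula of the following kind: a maximum of an entropy expression over distributions on alphabets of computably bounded size, subject to finitely many marginal constraints, Markov conditions, and nonstrict entropy inequalities, all computable from the instance.

(c) There is no computable $n_0(\mathcal I)$ for which $\max_{n\le n_0}C_n$ in (4) is always within one bit of capacity.

(d) For every sound, recursively axiomatized theory and every integer $g$, there is an instance for which the theory proves no rational upper bound on the capacity that is within $g$ bits of the truth.

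*Proof:* In (a), adding $g(N)$ to the output of the algorithm gives an effective upper bound. It exceeds $C(\mathcal I^j)$ by at most $2g(N^j)=o(j)$, contrary to (8). Part (c) follows from (a).

In (b), the feasible set is compact, and the functions involved have computable moduli of continuity. If the maximum is less than $D$, a sufficiently fine grid certifies this. A correct formula would therefore be an effective upper bound with no gap.

In (d), the infimum of the provable upper bounds is an effective upper bound. $\blacksquare$

The scale in (a) cannot be increased to $\log N$, since $0\le C\le\log N$.

## VIII. PROOFS

The two remaining proofs are numbered as in the references to them above: Section VI treats the channel, and Section VII the isometry system.

## VI. PROOF OF THEOREM 2

Put
$$r=2mk,\qquad \Lambda=k^3,\qquad D=k^5,\qquad R_0=d_1+mk+\Lambda.$$

A *table* is an $m\times2$ array $z=(z_{j,t})$ of $k$-bit words, with $j\in[m]$ and $t\in\{0,1\}$. Let $\mathcal Z$ be the set of the $2^r$ tables. A vector $t\in\{0,1\}^m$ selects one word from each row:
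$$z[t]=(z_{1,t_1},\ldots,z_{m,t_m}).$$
A sequence of $n$ tables is an $mn\times2$ array, to which the same notation applies.

The state $S=(A,Z,P,\Phi)$ has four independent uniform components:

- a seed $A\in\{0,1\}^{d_0}$;
- a table $Z\in\mathcal Z$;
- an injection $P:\mathcal Z\to\{0,1\}^\Lambda$, which gives each table a password;
- a function $\Phi:\mathcal Z\to\{0,1\}^D$, which gives each table an interference pattern.

The input is $X=(c,u,v,\kappa,\xi)$. Here $c$ is a label, $u,v\in\{0,1\}^{mk}$, $\kappa\in\{0,1\}^\Lambda$, and $\xi\in\{0,1\}^D$. A channel use is *accepted* if $\kappa=P(B)$ for some table $B$, necessarily unique, and
$$(A,c)\in\mathcal A,\qquad u=Z[\alpha(A,c)],\qquad v=B[\beta(A,c)]. \tag{9}$$
The output is $Y=(\Phi,B,Y')$. On acceptance, $Y'=\xi\oplus\Phi(Z)$. Otherwise $B=Y'=*$. This defines $\mathcal I_k$.

Before the proof we explain the design. The interference is too long to describe to the sender, so the receiver must remove it, and for this it needs $Z$. The helper can deliver $Z$ through $B$ by handing the sender a password. Since $B$ has no room for anything else, it must be nearly independent of the seeds.

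Meanwhile the link has room for only one of $u$ and $v$. Thus $Z[\alpha]$ and $B[\beta]$ must determine each other, whatever the seeds are. Comparing two seed sequences will give the isometry.

### A. Achievability

Let $\gamma$ be perfect, with length $n$ and permutation $\pi$. The helper defines $B^n$ by $B_{j,t}=Z_{\pi(j),t}$ for $j\in[mn]$. It sends
$$c^n=\gamma(A^n),\qquad u^n=Z^n[\alpha_\gamma(A^n)],\qquad \kappa_i=P_i(B_i)\quad(i\le n),$$
which takes exactly $nR_0$ bits.

The sender sets $v_j=u_{\pi(j)}$ and puts $nD$ message bits in $\xi^n$. By (6), every use is accepted. The receiver recovers $Z^n$ from $B^n$ and subtracts the interference. This code has rate $D$ and makes no errors.

### B. Converse

Suppose $C(\mathcal I_k)\ge D$. By Fano's inequality, some code satisfies
$$I(W;Y^n)\ge n(D-1/k). \tag{10}$$
We drop the superscript $n$ from sequences. Constants in $O(\cdot)$ depend only on $d_0,d_1,m$.

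We use two elementary facts. First, by the definition of entropy,
$$\Pr\{L=l\}\le2^{-\tau(l)}\ \text{ for all }l\quad\Longrightarrow\quad\mathbb E\,\tau(L)\le H(L), \tag{11}$$
and the same holds conditionally.

Second, let $L,L'$ be sequences of length $n$ over an alphabet of at most $2^r+1$ letters. Fano's inequality, applied to each coordinate, gives $H(L|L')\le n(h(\epsilon)+\epsilon r)$, where $\epsilon=\mathbb E\,d_H(L,L')/n$ and $h$ is the binary entropy function. Since $h(\epsilon)\le2\sqrt\epsilon$,
$$\mathbb E\,d_H(L,L')=O(n/k^2)\quad\Longrightarrow\quad H(L|L')=O(n/k). \tag{12}$$

*Step 1: Few uses are rejected.* Let $\mathcal E$ be the set of rejected positions, which is a function of $B$. Let $e=\mathbb E|\mathcal E|/n$. Since $W$ is independent of $\Phi$,
$$I(W;Y)\le I(W;B|\Phi)+n(1-e)D-H(Y'|W,B,\Phi).$$
Together with (10), this gives
$$neD+H(Y'|W,B,\Phi)\le I(W;B|\Phi)+n/k. \tag{13}$$
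The right side is at most $n(r+2)$. Hence
$$e=O(k^{-4}),\qquad H(\mathcal E)\le nh(e)=O(n/k). \tag{14}$$

*Step 2: The tables $B$ carry almost none of the message.* Run the code with an independent second message $W'$ and the same state, and let $B'$ be the resulting sequence of tables. The number of distinct valid passwords used at accepted positions is
$$N_1=\sum_i|\{B_i,B_i'\}\setminus\{*\}|.$$

Given $(W,W')$, a value of $(T,B,B')$ prescribes $N_1$ entries of the independent injections $P_i$, at most two for each $i$. Its probability is therefore at most $2^{-(\Lambda-1)N_1}$. By (11),
$$(\Lambda-1)\,\mathbb EN_1\le nR_0+2n(r+1),$$
so $\mathbb EN_1\le n+O(n/k^2)$.

Now $N_1=n-|\mathcal E|+|\{i:B_i'\notin\{*,B_i\}\}|$. Thus
$$\mathbb E\,d_H(B,B')\le\mathbb EN_1-n+2ne=O(n/k^2).$$
The message is independent of $S$, and $B,B'$ are independent given $S$. By (12),
$$I(W;B|\Phi)\le I(W;B|S)\le H(B|S)\le H(B|B')=O(n/k).$$
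Substitution in (13) yields
$$H(Y'|W,B,\Phi)=O(n/k). \tag{15}$$

*Step 3: The tables $B$ and $Z$ almost determine each other.* Let $\tilde S$ be a conditionally independent copy of $S$ given $(W,Y)$, with tables $\tilde Z$ and description $\tilde T$. Both states have the same $\Phi$ and produce the same output. Hence, for $i\notin\mathcal E$,
$$\Phi_i(Z_i)\oplus\Phi_i(\tilde Z_i)=\xi_i(W,T)\oplus\xi_i(W,\tilde T). \tag{16}$$

Let $N_2$ count the positions $i\notin\mathcal E$ with $Z_i\ne\tilde Z_i$. Given $W$, a value of $(T,\tilde T,Z,\tilde Z,\mathcal E)$ imposes $N_2$ independent equations (16) on $\Phi$, each of probability $2^{-D}$. By (11),
$$D\,\mathbb EN_2\le2nR_0+2nr+n=O(nk^3).$$
It follows that $\mathbb E\,d_H(Z,\tilde Z)=O(n/k^2)$. By (12),
$$H(Z|W,Y)\le H(Z|\tilde Z)=O(n/k).$$

Write $G=(W,\Phi)$, which is independent of $(A,Z,P)$. Adding (15) gives $H(Z|G,B)=O(n/k)$, so $I(Z;B|G)\ge nr-O(n/k)$. Also $H(B|G)\le nr+H(\mathcal E)$. Therefore
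$$H(B|G)\ge nr-O(n/k),\qquad H(B|Z,G)=O(n/k). \tag{17}$$
In particular,
$$I(A;G,Z,B)=I(A;B|G,Z)=O(n/k). \tag{18}$$

*Step 4: The link has room for only one selection.* Given $(A,Z,G)$, a value of $(T,B)$ prescribes one entry of $P_i$ at each accepted position. By (11),
$$H(T,B|A,Z,G)\ge n(1-e)\Lambda.$$
By (14) and (17), $H(T|A,Z,B,G)\ge n\Lambda-O(n/k)$. Since $H(T)\le nR_0$,
$$I(T;A,Z,B|G)\le nmk+O(n). \tag{19}$$

Let $\Gamma$ be the sequence of labels that the sender inputs, and put
$$\boldsymbol\alpha=(\alpha(A_i,\Gamma_i))_{i\le n},\qquad \boldsymbol\beta=(\beta(A_i,\Gamma_i))_{i\le n}.$$
Let $\bar B$ be $B$ with each $*$ replaced by the zero table. Define $U=Z[\boldsymbol\alpha]$ and $V=\bar B[\boldsymbol\beta]$.

Outside $\mathcal E$, these agree with the inputs $u,v$, which are functions of $(W,T)$. Thus $H(U,V|G,T)\le H(\mathcal E)+2mk\,ne=O(n)$. Also $(U,V)$ is a function of $(A,\Gamma,Z,B)$. Hence
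$$
\begin{aligned}
H(U,V|G,A,\Gamma)&\le I(T;Z,B|G,A,\Gamma)+O(n)\\
&\le I(T;A,Z,B|G)+H(\Gamma)+O(n)\\
&\le nmk+O(n).
\end{aligned}\tag{20}
$$

*Step 5: Distances are preserved.* Let $(\hat A,\hat\Gamma)$ be any further random pair for which $(G,Z,B,\hat A,\hat\Gamma)$ has the same law as $(G,Z,B,A,\Gamma)$. Define $\hat{\boldsymbol\alpha},\hat{\boldsymbol\beta},\hat U,\hat V$ from it as above. We claim that
$$\big|\mathbb E\,d_H(\boldsymbol\alpha,\hat{\boldsymbol\alpha})-\mathbb E\,d_H(\boldsymbol\beta,\hat{\boldsymbol\beta})\big|=O(n/k). \tag{21}$$

Let $L=(G,A,\Gamma,\hat A,\hat\Gamma)$. The seeds and labels occupy $O(n)$ bits. By (14) and (17), each of $Z$ and $\bar B$ has entropy at least $nr-O(n)$ given $L$.

Suppose $L$ selects $N$ words from one of these two arrays. The other words have conditional entropy at most $k(2mn-\mathbb EN)$. The selected words therefore have conditional entropy between $k\,\mathbb EN-O(n)$ and $k\,\mathbb EN$.

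In particular, $H(U|L)$ and $H(V|L)$ are at least $nmk-O(n)$. By (20),
$$H(V|U,L)=O(n),\qquad H(U|V,L)=O(n).$$
The same holds for $\hat U,\hat V$. Consequently,
$$|H(U,\hat U|L)-H(V,\hat V|L)|=O(n).$$
The pair $(U,\hat U)$ consists of $mn+d_H(\boldsymbol\alpha,\hat{\boldsymbol\alpha})$ distinct entries of $Z$. The pair $(V,\hat V)$ consists of $mn+d_H(\boldsymbol\beta,\hat{\boldsymbol\beta})$ distinct entries of $\bar B$. Applying the selection bound and dividing by $k$ proves (21).

*Step 6: Extraction of a strategy.* Marton's inequality [12] implies that any law $\mu$ on $\{0,1\}^N$ can be coupled to the uniform law with expected Hamming distance at most $\sqrt{N(N-H(\mu))}$.

Apply this to the law of $A$ given each value of $(G,Z,B)$. By (18) and Jensen's inequality, we obtain a uniform $A^*$, independent of $(G,Z,B)$, with
$$\mathbb E\,d_H(A,A^*)=O(n/\sqrt k). \tag{22}$$

By functional representation, we may write $(A,\Gamma)=\psi(A^*,\Omega)$, where $\Omega$ includes $(G,Z,B)$ and is independent of $A^*$. For each value of $\Omega$, the second component of $\psi(\cdot,\Omega)$ is a strategy $\gamma_\Omega$.

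For any function $\Delta(\Omega)$, the sequence $A^*\oplus\Delta(\Omega)$ is again uniform and independent of $\Omega$. Step 5 therefore applies to
$$(\hat A,\hat\Gamma)=\psi(A^*\oplus\Delta(\Omega),\Omega).$$
Replacing $A$ by $A^*$ changes at most $m\,d_H(A,A^*)$ coordinates in each of $\boldsymbol\alpha$ and $\boldsymbol\beta$, and likewise for the second copy. By (21) and (22),
$$|\mathbb E\,F_{\gamma_\Omega}(\Delta(\Omega))|=O(n/\sqrt k).$$

Choose $\Delta(\Omega)$ first to maximize and then to minimize $F_{\gamma_\Omega}$. Since $F_{\gamma_\Omega}(0)=0$, we get
$$\mathbb E\max_\Delta|F_{\gamma_\Omega}(\Delta)|=O(n/\sqrt k).$$
Finally, $(A_i^*,\Gamma_i)$ is admissible unless $i\in\mathcal E$ or $A_i\ne A_i^*$. Hence $\mathbb E\operatorname{def}(\gamma_\Omega)=O(1/\sqrt k)$, and some strategy has defect this small. $\blacksquare$

## VII. PROOF OF THEOREM 3

A *test* consists of a finitely generated free group, a finite nonempty set $\mathcal K$ of its elements, and a family $\mathcal F$ of subsets of $\mathcal K$. An action of the group on a finite nonempty set is simply a choice of one permutation for each generator. A point $x$ *passes* the test if
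$$\{w\in\mathcal K:wx=x\}\in\mathcal F.$$

*Proposition 1 ([7], [8]):* There is an algorithm that maps each Turing machine to a test with the following properties. If the machine halts, all points of some finite action pass. If it does not, there is an $\eta>0$ such that at least a fraction $\eta$ of the points fail in every finite action.

This is [8, Theorem 1.1] combined with the reduction from tailored games to subgroup tests in [7]. A subgroup test there is a weighted finite list of conditions of the above form. We impose all conditions of positive weight at once, which preserves both conclusions.

We also need some Fourier analysis. For $I\subseteq[N]$, let $\chi_I(a)=(-1)^{\sum_{i\in I}a_i}$, and expand functions on $\{0,1\}^N$ as $f=\sum_I\hat f(I)\chi_I$. In Fourier expansions we identify a bit $b$ with $(-1)^b$. Put $W_1(f)=\sum_{|I|=1}\hat f(I)^2$. A *dictator* is a single coordinate or its complement.

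*Proposition 2 ([10]; see [11, Section 2.5]):* There is a positive integer $K_0$ such that every Boolean function $f$ differs from some dictator with probability at most $K_0(1-W_1(f))$.

The plan is to give each point some random identifying bits. Its label will claim to list the bits of the points $wx$. The isometry will force these claims to be true for some action, and admissibility will check the test.

### A. Three Lemmas

Agreement between identifying bits can certify that a word fixes a point. We first rewrite the test so that only certificates of this kind are needed.

*Lemma 1:* From a test one can compute a new test $(\mathcal L,\mathcal F')$, with $|\mathcal L|\ge2$ and with additional generators including one called $J$, such that:

(a) $\mathcal F'$ is closed under taking supersets.

(b) If $J$ acts without fixed points, every point that passes the new test passes the old one.

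(c) If all points of an action on $[n]$ pass the old test, then all points of some action on $[n]\times\{0,1\}$, with $J(i,b)=(i,1-b)$, pass the new one.

*Proof:* For $w\in\mathcal K$ and $j=1,2,3$, add a generator $g_{w,j}$ and let
$$w^{(j)}=g_{w,j}Jg_{w,j}^{-1}w.$$
Let $\mathcal L$ consist of $\mathcal K$ and all the $w^{(j)}$. Put $F'\in\mathcal F'$ if, for some $F\in\mathcal F$, the set $F'$ contains $F$ and contains at least one $w^{(j)}$ for each $w\in\mathcal K\setminus F$. Part (a) is immediate.

If $J$ has no fixed points, neither do its conjugates. Then $w^{(j)}x=x$ implies $wx\ne x$, which gives (b).

For (c), let the old generators act on the first coordinate. The graph on $[n]$ with edges $\{i,wi\}$, for $wi\ne i$, has degree at most two, so it is a union of three matchings. Copy each matching to both layers, and join $(i,0)$ to $(i,1)$ for every unmatched $i$. The result is an involution without fixed points, and hence a conjugate of $J$. Choose $g_{w,j}$ to be the conjugating permutation. Every point moved by $w$ is then fixed by some $w^{(j)}$. $\blacksquare$

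*Lemma 2:* Let $Q$ be a real function on $\{0,1\}^N$ with $\sum_I|\hat Q(I)|\le M$ and $\|Q\|_\infty\le\epsilon M$, where $0<\epsilon\le1$. Then
$$\sum_{|I|=1}|\hat Q(I)|\le3\sqrt\epsilon\,M,\qquad \sum_{I\in\mathcal M}|\hat Q(I)|\le3\sqrt\epsilon\,M$$
for every family $\mathcal M$ of disjoint pairs.

*Proof:* Let $Q_j$ be the part of $Q$ of degree $j$. For fixed $\Delta$ and $|\theta|\le1$, the number $q(\theta)=\sum_j\theta^jQ_j(\Delta)$ is the average of $Q$ over a noisy copy of $\Delta$. Thus $|q(\theta)|\le\epsilon M$.

The combinations $q(\theta)-q(-\theta)$ and $q(\theta)+q(-\theta)-2q(0)$ give
$$|Q_1(\Delta)|\le(\epsilon/\theta+\theta^2)M,\qquad |Q_2(\Delta)|\le(2\epsilon/\theta^2+\theta^2)M.$$
At $\theta=\epsilon^{1/4}$, both bounds are at most $3\sqrt\epsilon M$.

The first sum in the lemma equals $\|Q_1\|_\infty$. For the second, choose $\Delta$ uniformly subject to $\chi_I(\Delta)=\operatorname{sign}\hat Q(I)$ for $I\in\mathcal M$, with $\operatorname{sign}0=1$. Every other character of degree two then has mean zero. The second sum is therefore $\mathbb E\,Q_2(\Delta)$. $\blacksquare$

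*Lemma 3:* Let $\mu_j,\nu_j$, for $0\le j<s$, be nonnegative integer-valued functions on a finite set, with $\mu_j\le1$ and $\|\mu_j\|_1=\|\nu_j\|_1$. If
$$\Big\|\sum_j2^j(\nu_j-\mu_j)\Big\|_1\le\zeta,$$
then $\|\nu_j-\mu_j\|_1\le K_s\zeta$ for every $j$, where $K_s$ depends only on $s$.

*Proof:* Take $j=s-1$. At a point where $\nu_j-\mu_j=z\ge1$, the weighted sum is at least $2^jz-(2^j-1)\ge z$. So the positive part of $\nu_j-\mu_j$ has mass at most $\zeta$, and $\|\nu_j-\mu_j\|_1\le2\zeta$. Remove this term and repeat. $\blacksquare$

### B. Construction of the System

Apply Proposition 1 and Lemma 1. Let $\mathcal W$ be the finite set consisting of the identity $1$, the generators, their inverses, and all suffixes of the reduced words in $\mathcal L$.

Position $i$ holds the two points $(i,0)$ and $(i,1)$, and $J$ denotes their exchange. For each of these points $x$:

- the seed has a bit $a^l_x$ for every $l\in\mathcal L$;
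- the label has a bit $c^l_{w,x}$ for every $l\in\mathcal L$ and $w\in\mathcal W\setminus\{1,J\}$.

We also write $c^l_{1,x}=a^l_x$ and $c^l_{J,x}=a^l_{Jx}$. A seed and label are admissible if, at both points,
$$\{l\in\mathcal L:c^l_{l,x}=a^l_x\}\in\mathcal F'. \tag{23}$$

The maps $\alpha$ and $\beta$ are assembled from *rules*. Each rule contributes one bit to $\alpha$ and one bit to $\beta$ at each point $x$.

| Rule | Indices | Bit of $\alpha$ | Bit of $\beta$ |
|---|---|---|---|
| Copy | $w\in\mathcal W,\ l\in\mathcal L$ | $a^l_x$ | $c^l_{w,x}$ |
| Product | $u,v,uv\in\mathcal W,\ l\ne l'$ | $a^l_x\oplus c^{l'}_{u,x}$ | $c^l_{v,x}\oplus c^{l'}_{uv,x}$ |

Number the product rules $0,\ldots,t-1$, and repeat product rule $j$ exactly $2^j$ times. Put $K=2^{t+2}K_0$. Number the copy rules $0,\ldots,s-1$, and repeat copy rule $j$ exactly $K2^j$ times. This defines $\Sigma$.

### C. The Halting Case

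Take the action in Lemma 1(c), and use the strategy $c^l_{w,x}=a^l_{wx}$.

For a copy rule, the $\beta$-bit at $x$ equals the $\alpha$-bit at $wx$. For a product rule, it equals the $\alpha$-bit at $vx$. Since group elements act as permutations, (6) holds.

The set in (23) contains every $l$ that fixes $x$, so it belongs to $\mathcal F'$ by Lemma 1(a). The strategy is perfect.

### D. The Nonhalting Case

Suppose there is a sequence of strategies whose defects tend to zero. Here $o(n)$ denotes a quantity whose ratio to the length $n$ tends to zero along this sequence. We will construct actions in which only $o(n)$ of the $2n$ points fail, contrary to Proposition 1.

By (7), changing $o(n)$ label bits in expectation leaves the defect tending to zero. We will modify the strategies twice in this way.

Regard all bits as functions of the uniform seed sequence. For a Boolean function $f$,
$$\Pr\{f(A)\ne f(A\oplus\Delta)\}=\frac12-\frac12\sum_I\hat f(I)^2\chi_I(\Delta).$$
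Hence $Q=-2F_\gamma$ has coefficients
$$\hat Q(I)=\sum_{f\text{ a bit of }\alpha_\gamma}\hat f(I)^2-\sum_{f\text{ a bit of }\beta_\gamma}\hat f(I)^2. \tag{24}$$
Their absolute values sum to at most $2mn$, and $\|Q\|_\infty=o(n)$. By Lemma 2,
$$\sum_{|I|=1}|\hat Q(I)|=o(n),\qquad \sum_{I\in\mathcal M}|\hat Q(I)|=o(n) \tag{25}$$
uniformly over families $\mathcal M$ of disjoint pairs. These conclusions also hold after each modification.

*Step 1: The label bits are dictators.* Let
$$\lambda=\sum_{w,l,x}\big(1-W_1(c^l_{w,x})\big).$$
By Proposition 2, there are dictators approximating the $c^l_{w,x}$ whose error probabilities sum to at most $K_0\lambda$.

Let $f$ be a $\beta$-bit of a product rule, and let $\bar f$ be the XOR of the two corresponding dictators. Since $W_1(\bar f)=0$, Parseval's identity gives
$$W_1(f)\le\|f-\bar f\|_2^2=4\Pr\{f\ne\bar f\}.$$
Summed over $x$ for one rule, this is at most $4K_0\lambda$.

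Now sum (24) over $|I|=1$. The copy rules contribute at least $K\lambda$, so
$$\sum_{|I|=1}\hat Q(I)\ge K\lambda-(2^t-1)4K_0\lambda=4K_0\lambda.$$
By (25), $\lambda=o(n)$. Replace every label bit by its dictator.

Each bit of each rule is now a character up to sign. For a rule $\rho$, let $\mu_\rho(I)$ count the points whose $\alpha$-bit is $\pm\chi_I$. Define $\nu_\rho(I)$ similarly for $\beta$. Both functions have total mass $2n$.

*Step 2: The dictators define permutations.* Only the copy rules now contribute to (24) in degree one, and they satisfy $\mu_\rho\le1$. By (25) and Lemma 3,
$$\|\mu_\rho-\nu_\rho\|_1=o(n)$$
for every copy rule $\rho=(w,l)$.

Thus, apart from $o(n)$ exceptions, the bits $c^l_{w,x}$ copy distinct seed bits with the same superscript $l$. After changing the exceptions, we have permutations $\sigma^l_w$ of the points and constants $b^l_{w,x}$ such that
$$c^l_{w,x}=a^l_{\sigma^l_wx}\oplus b^l_{w,x}\qquad\text{for all }x. \tag{26}$$
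By our conventions, $\sigma^l_1$ is the identity and $\sigma^l_J=J$.

*Step 3: The permutations compose correctly.* Only the product rules contribute in degree two. For the rule $\rho=(u,v,l,l')$, the functions $\mu_\rho$ and $\nu_\rho$ are the indicators of the families
$$\big\{\{(l,x),(l',\sigma^{l'}_ux)\}\big\}_x\quad\text{and}\quad\big\{\{(l,\sigma^l_vx),(l',\sigma^{l'}_{uv}x)\}\big\}_x.$$
Each is a family of disjoint pairs, because $l\ne l'$.

The degree-two coefficients of $Q$ are therefore supported on $2t$ such families. By (25), their absolute values sum to $o(n)$. Lemma 3 gives $\|\mu_\rho-\nu_\rho\|_1=o(n)$ for every product rule.

Write $\approx$ for equality outside $o(n)$ points. Comparing the two families yields
$$\sigma^{l'}_{uv}\approx\sigma^{l'}_u\sigma^l_v. \tag{27}$$
Taking $u=1$ shows that $\sigma^{l'}_v\approx\sigma^l_v$. Fix one superscript and omit it. Then $\sigma_{uv}\approx\sigma_u\sigma_v$ whenever $u,v,uv\in\mathcal W$. In particular, $\sigma_{g^{-1}}\approx\sigma_g^{-1}$ for each generator $g$.

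Let the free group act by assigning $\sigma_g$ to each generator $g$. Since $\mathcal W$ is closed under suffixes, induction on word length shows that all but $o(n)$ points satisfy
$$wx=\sigma^l_wx\qquad\text{for all }w\in\mathcal W,\ l\in\mathcal L. \tag{28}$$

*Step 4: Almost all points pass.* Suppose $x$ satisfies (28) and fails the test $(\mathcal L,\mathcal F')$. For each $l$ with $lx\ne x$, the bit $c^l_{l,x}\oplus a^l_x$ is uniform, by (26). These bits are independent, since different superscripts involve disjoint seed coordinates.

With probability at least $2^{-|\mathcal L|}$, they all equal one. The set in (23) is then contained in $\{l:lx=x\}$. The latter is not in $\mathcal F'$, so by Lemma 1(a) neither is the former. The position holding $x$ is then inadmissible.

The expected number of inadmissible positions is $o(n)$, and each position holds two points. Hence only $o(n)$ points fail the new test. Since $J$ has no fixed points, Lemma 1(b) shows that only $o(n)$ points fail the original test. This contradicts Proposition 1, so $\operatorname{def}(\Sigma)>0$. $\blacksquare$

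## CONCLUSION

The capacity $C(R_0)$ has single-letter formulas at both ends of its range. In between, it can be approached from below by (4), but no algorithm approaches it from above for all channels. The obstruction is present for deterministic channels and persists when any fixed additive error is allowed.

Our channels have very large alphabets, so particular channels and classes such as (3) may still be solved exactly. The proof also uses two features of the model: the helper does not know the message, and the receiver does not see the description. It does not decide what happens when either feature is removed.

## REFERENCES

[1] C. E. Shannon, "Coding theorems for a discrete source with a fidelity criterion," *IRE Nat. Conv. Rec.*, part 4, 1959.

[2] T. M. Cover and M. Chiang, "Duality between channel capacity and rate distortion with two-sided state information," *IEEE Trans. Inf. Theory*, vol. 48, 2002.

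[3] S. I. Gelfand and M. S. Pinsker, "Coding for channel with random parameters," *Probl. Contr. Inf. Theory*, vol. 9, 1980.

[4] C. Heegard and A. El Gamal, "On the capacity of computer memory with defects," *IEEE Trans. Inf. Theory*, vol. 29, 1983.

[5] A. Rosenzweig, Y. Steinberg, and S. Shamai, "On channels with partial channel state information at the transmitter," *IEEE Trans. Inf. Theory*, vol. 51, 2005.

[6] G. Keshet, Y. Steinberg, and N. Merhav, "Channel coding in the presence of side information," *Found. Trends Commun. Inf. Theory*, vol. 4, 2008.

[7] L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, "The Aldous–Lyons conjecture I: Subgroup tests," arXiv:2408.00110.

[8] L. Bowen, M. Chapman, and T. Vidick, "The Aldous–Lyons conjecture II: Undecidability," arXiv:2501.00173.

[9] Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, "MIP\* = RE," arXiv:2001.04383.

[10] E. Friedgut, G. Kalai, and A. Naor, "Boolean functions whose Fourier transform is concentrated on the first two levels," *Adv. Appl. Math.*, vol. 29, 2002.

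[11] R. O'Donnell, *Analysis of Boolean Functions*. Cambridge Univ. Press, 2014.

[12] K. Marton, "A simple proof of the blowing-up lemma," *IEEE Trans. Inf. Theory*, vol. 32, 1986.

[13] R. Ahlswede and T. S. Han, "On source coding with side information via a multiple-access channel and related problems in multi-user information theory," *IEEE Trans. Inf. Theory*, vol. 29, 1983.

[14] T. M. Cover and Y.-H. Kim, "Capacity of a class of deterministic relay channels," arXiv:cs/0611053.

[15] A. El Gamal, A. Gohari, and C. Nair, "A strengthened cutset upper bound on the capacity of the relay channel and applications," arXiv:2101.11139.

[16] A. Lapidoth, L. Wang, and Y. Yan, "State-dependent channels with a message-cognizant helper," preprint, 2023.

[17] J. Körner, "The concept of single-letterization in information theory," in *Open Problems in Communication and Computation*. Springer, 1987.

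[18] D. Elkouss and D. Pérez-García, "Memory effects can make the transmission capability of a communication channel uncomputable," *Nature Commun.*, vol. 9, 2018.

[19] H. Boche, R. F. Schaefer, and H. V. Poor, "Shannon meets Turing: Algorithmic computability of the capacities of finite-state channels," *Commun. Inf. Syst.*, vol. 20, 2020.

[20] C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," *IEEE Trans. Inf. Theory*, vol. 69, 2023.

[21] L. Kühne and G. Yashfe, "On entropic and almost multilinear representability of matroids," arXiv:2206.03465.

[22] A. Bhattacharyya, A. Mehta, and Y. Zhao, "On the undecidability of quantum channel capacities," arXiv:2601.22471.

[23] C. T. Li, "First-order theory of probabilistic independence and single-letter characterizations of network capacity region," *IEEE Trans. Inf. Theory*, vol. 69, 2023.
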